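# The Sharp Threshold of the Commuting Lovász Local Lemma Is Uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** When a local Hamiltonian is known only through its interaction graph and the relative ranks of its terms, a local lemma may still certify that it is frustration-free. The best possible such lemma is known for classical terms and for arbitrary quantum terms. However, the intermediate case of commuting terms has remained open. We show that it has no computable solution. For an absolute constant $\varepsilon>0$, no algorithm can distinguish ranks that admit a frustrated commuting Hamiltonian from ranks that admit none even after multiplication by $1+\varepsilon$. The question resembles one of partial identification: qudits of unknown dimension are reduced to classical strata, and the resulting polynomial programs are bounded from the primal and dual sides. A dimension-free bound on one small program lets us force any frustrated Hamiltonian to play a prescribed nonlocal game. It follows that worst-case qudit dimensions obey no computable bound. An explicit example also separates the commuting lemma from the classical variable lemma.

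> The tight region for CLLL requires characterization not only due to the various applications in CLH, but also because it may help us to understand the role of non-commutation in the quantum world.
>
> He, Li, Sun and Zhang (2019)

## 1 Introduction

A local lemma guarantees that a system of constraints can be satisfied, using only the size of each constraint and the pattern of overlaps. The exact reach of this guarantee is understood in two settings. For events determined by independent random variables, it is given by a finite optimization problem (He et al., 2017). For arbitrary projectors on qudits, it is given by Shearer's criterion (Sattath et al., 2016; He et al., 2019). Between these lie the commuting projectors, which include the Hamiltonians of stabilizer codes. He et al. (2019) pose the complete characterization of the commuting region as the second of two problems. They solve the first and give partial results on the second.

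In this paper, we settle the second problem in the negative. Membership in the commuting region is undecidable, and its complement is exactly as hard as the halting problem. Undecidability persists with a fixed multiplicative gap, when every term acts on at most eight qudits, and when all but six qudits belong to at most three terms.

Our approach has a parallel in causal inference. Duarte et al. (2021) bound causal effects in three steps. They replace latent variables of unknown cardinality by finitely many strata, write a polynomial program over those strata, and enclose its value between primal and dual bounds. A local lemma has the same form. The qudits are the latent variables, the ranks are the available evidence, and the target is the relative dimension of the ground space. We use stratification and dual bounds to control all but six qudits of our construction, whatever their dimensions. The controlled qudits then test how the remaining six behave.

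Sections 3 and 4 describe the stratification and the programs. Section 5 gives a dimension-free dual bound and builds a general test from it. Section 6 applies the test to nonlocal games, and Section 7 deduces undecidability from the theorem MIP\* = RE (Ji et al., 2020). Section 8 separates the commuting and classical regions without using that theorem. Sections 9–10 discuss limitations and open questions. Longer proofs appear in the appendix.

## 2 Related Literature

The local lemma is due to Erdős and Lovász (1975), and Shearer (1985) found its optimal form for abstract dependency graphs. Kolipaka and Szegedy (2011) showed that Shearer's criterion need not be tight when events are generated by independent variables. He et al. (2017) characterized this variable setting by discretizing the variables. Similar reductions appear in extremal graph theory (Bondy et al., 2006) and in the study of causal networks (Rosset et al., 2018; Duarte et al., 2021).

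Ambainis et al. (2012) introduced the quantum local lemma. Sattath et al. (2016) proved that Shearer's criterion suffices for it. He et al. (2019) proved that the criterion is also necessary, with an explicit bound on the dimensions required.

That paper is the closest to ours. For commuting terms, it shows that Shearer's criterion is tight when the dependency graph is a tree, and is not tight when that graph has an induced cycle of length at least four. It also shows that the commuting and classical regions coincide when no two terms share more than one qudit. To our knowledge, no general characterization was available, and no example separating these two regions was known.

We use several existing ideas. The decomposition of a shared qudit is due to Bravyi and Vyalyi (2005). The classical version of our three-term program was studied by Bondy et al. (2006) and Baber et al. (2010), and He, Li and Sun (2023) prove related lower bounds on overlaps between events on cycles. Our copying step adapts Tovey (1984). Treating a game's questions as additional sources follows Fritz (2012). The new steps are the test in Proposition 4 and the embedding in Theorem 1.

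## 3 Preliminaries

All Hilbert spaces are finite-dimensional, and $\operatorname{tr}$ is the **normalized** trace, so $\operatorname{tr}1=1$. An operator has *scope* $S$ if it acts trivially on the qudits outside $S$. We often use that $\operatorname{tr}(MN)\ge0$ for positive semidefinite $M$ and $N$.

### 3.1 Designs and Thresholds

A *design* $\mathcal D$ is a finite set of qudits, of unspecified dimension, and a finite list of terms. Term $i$ has a nonempty scope $S_i$ and a rational *budget* $p_i\in(0,1]$.

A *realization at scale* $\lambda$ chooses the dimensions and pairwise commuting orthogonal projectors $P_i$, with scopes $S_i$ and $\operatorname{tr}P_i\le\lambda p_i$. It is *frustrated* if $\prod_i(1-P_i)=0$. It is *diagonal* if all $P_i$ are diagonal in the standard product basis. The design is *safe* at scale $\lambda$ if no realization at that scale is frustrated. Its *commuting threshold* $\lambda^*(\mathcal D)$ is the infimum of the unsafe scales.

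He et al. (2019) prescribe the traces exactly, which makes no difference at rational values. A trace can be raised by replacing $P_i$ with $P_i\otimes1+(1-P_i)\otimes Q_i$, where $Q_i$ is a projector on a new factor attached to a qudit in $S_i$. This preserves commutation and frustration. Thus $p$ lies in their commuting region exactly when $\mathcal D$ is safe at scale 1.

The *classical threshold* $\lambda^{\rm cl}(\mathcal D)$ is defined in the same way, with independent random variables in place of qudits and events in place of projectors. Frustration then means that some event occurs almost surely.

### 3.2 Nonlocal Games

A *game* draws questions $(q,q')$ from a rational distribution $\mu$ on a finite set, with positive marginals $\mu_A$ and $\mu_B$. Alice sees $q$ and Bob sees $q'$. They answer $a,b\in\mathbb Z_m$, and a table specifies which answers win. The *entangled value* is the supremum of the winning probability over finite-dimensional quantum strategies. The *classical value* allows only shared randomness.

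Let $\{M^q_a\}$ and $\{N^{q'}_b\}$ be projective measurements on one space. Players who share a maximally entangled state, and measure $M^q$ and the transpose of $N^{q'}$, answer $(a,b)$ with probability $\operatorname{tr}(M^q_aN^{q'}_b)$. If all these projectors are diagonal, a shared random basis vector gives the same probabilities classically.

We call such measurements a *perfect compatible strategy* if two conditions hold whenever $\mu(q,q')>0$. All $M^q_a$ commute with all $N^{q'}_b$, and $M^q_aN^{q'}_b=0$ for losing answers.

**Fact 1** (Ji et al., 2020, Section 12). *From a Turing machine one can compute a game with the following property. If the machine halts on the empty input, the game has a perfect compatible strategy. Otherwise, its entangled value is at most $1/2$.*

Ji et al. obtain the first case with a projective, consistent and commuting ("PCC") strategy of value 1. Consistent measurements commute with the reduced state $\rho$ and answer $(a,b)$ with probability $\operatorname{Tr}(\rho M^q_aN^{q'}_b)$. Restricting to the support of $\rho$ gives the form above.

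### 3.3 Stratifying a Qudit

When terms overlap at only one site, that site behaves like a classical random variable. The following result plays the role of principal stratification.

**Proposition 1** (after Bravyi and Vyalyi, 2005). *Let $P_1,\dots,P_r$ be commuting projectors on $W\otimes E_1\otimes\dots\otimes E_r$, where $P_i$ acts only on $W\otimes E_i$. There is an orthogonal decomposition*
$$W=\bigoplus_s W_s,\qquad W_s=W_{s,0}\otimes W_{s,1}\otimes\dots\otimes W_{s,r},$$
*such that $P_i$ preserves each summand and acts there only on $W_{s,i}\otimes E_i$.*

*Let $\operatorname{tr}(P_i\mid s)$ be the normalized trace of this restriction. The operator $\sum_s\operatorname{tr}(P_i\mid s)\,1_{W_s}$ acts trivially on every tensor factor of $W$ on which $P_i$ does. It is diagonal if $P_i$ is.*

We call the summands *strata* and give $s$ the mass $\dim W_s/\dim W$. Then $\operatorname{tr}P_i$ is the mean of $\operatorname{tr}(P_i\mid s)$.

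## 4 Formulating the Polynomial Program

Once dimensions are fixed, a frustrated realization is a solution of
$$P_i=P_i^*=P_i^2,\qquad P_iP_j=P_jP_i,\qquad \operatorname{tr}P_i\le\lambda p_i,\qquad \prod_i(1-P_i)=0. \tag{1}$$
These are polynomial conditions on the real and imaginary parts of the local matrix entries.

**Proposition 2.** *(a) For given dimensions and rational $\lambda$, feasibility of (1) is decidable. Hence the designs that are unsafe at scale 1 are recursively enumerable.*

*(b) In the classical problem, a variable that lies in $\Delta$ scopes needs at most $\Delta+1$ values. Hence $\lambda^{\rm cl}$ is computable, and a frustrated diagonal realization exists at every scale above $\lambda^{\rm cl}$.*

Part (b) is known (He et al., 2017). Part (a) supplies primal bounds: searching through larger dimensions gives upper bounds that decrease to $\lambda^*$. A local lemma supplies dual bounds, which approach $\lambda^*$ from below. We will show that no algorithm makes the two meet.

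## 5 Bounding a Program in Every Dimension

We begin with three terms arranged in a triangle. Define
$$\tau(a)=\frac12-a+\frac{\max(2\sqrt a-1,\,0)}{24}.$$

**Proposition 3.** *Let $A,B,C$ be commuting projectors with scopes $\{y,z\},\{z,x\},\{x,y\}$, and let $\varepsilon\ge0$. If $\operatorname{tr}A\le a$ and $\operatorname{tr}B,\operatorname{tr}C\le(1+\varepsilon)/4$, then*
$$\operatorname{tr}\big[(1-A)(1-B)(1-C)\big]\ \ge\ \tau(a)-\varepsilon/2 .$$

A primal solution attains this bound at $a=1/4$ and $\varepsilon=0$. On three fair bits, the events $\{y<z\}$, $\{z<x\}$ and $\{x<y\}$ leave exactly $\{x=y=z\}$.

At this point the slope of $\tau$ changes from $-1$ to $-11/12$. A shortfall in the budget of $A$ therefore counts in full, while part of any excess is wasted. Along a chain of $n$ such triangles, the effect of a shortfall decays like $1/n$, but the effect of an excess decays geometrically. When several long chains meet, a shortfall in one cannot be offset by bounded excesses in the others.

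This lets a design test several conditions at once. A *probe scheme* consists of:

- a finite set of *core* qudits;
- finitely many *probes* $e$, each with a scope $S_e$ in the core and a rational *rate* $r_e\in(0,1]$;
- a family of *patterns*, each a nonempty set of at most eight probes.

**Proposition 4.** *Fix $\eta\in(0,1/10]$ and an integer $K\ge4$. There is a rational $\varepsilon>0$, and an algorithm that turns any probe scheme into a design, with the following properties.*

*(a) Suppose there are commuting projectors $O_e$, with scopes $S_e$ and $\operatorname{tr}O_e\le r_e$, such that on every joint eigenvector all probes of some pattern equal 1. Then the design is unsafe at scale 1.*

*(b) Suppose the design has a frustrated realization at scale $1+\varepsilon$. Then there are commuting positive semidefinite operators $L_e$, with scopes $S_e$ and $\operatorname{tr}L_e\le(1+\eta)r_e$, such that on every joint eigenvector either some $L_e>K$ or all probes of some pattern have $L_e>1-\eta$. If the realization is diagonal, so are the $L_e$.*

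*(c) Every qudit outside the core lies in at most three scopes. Every scope has size at most $\max(8,\,1+\max_e|S_e|)$.*

We call $L_e$ the *load* of $e$, and say that $e$ is *lit* when $L_e>1-\eta$. The constant $\varepsilon$ does not depend on the scheme. The construction is in Appendix A.

## 6 Embedding a Nonlocal Game

A game cannot be placed in a design directly, because the players' measurements need not commute on pairs of questions that are never asked. We therefore add a coin that activates only one player at a time. We also add a referee, who holds both answers but cannot see the coin. The referee must agree with whichever player is active, and so must agree with both.

Given a game, choose a rational $\theta\in(0,1]$ and a positive integer $H$ such that
$$t(q,q')=\frac{H\theta\,\mu(q,q')}{\mu_A(q)\mu_B(q')}$$
is always an integer between $0$ and $H$. The core has six qudits. Qudit $i$ carries a set of labels with a distribution $\nu_i$.

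| Qudit | Label | Distribution |
|---|---|---|
| 1 | mask $k=(k_1,k_2)\in\mathbb Z_m^2$ | uniform |
| 2 | question $q$ | $\mu_A$ |
| 3 | question $q'$ | $\mu_B$ |
| 4 | $h\in\mathbb Z_H$ | uniform |
| 5 | $h'\in\mathbb Z_H$ | uniform |
| 6 | coin $c\in\{0,1\}$ | uniform |

Write $u=(k,q,q',h,h')$ and $\nu=\nu_1\otimes\dots\otimes\nu_5$. Call $u$ *tested* if $(h-h')\bmod H<t(q,q')$. The tested set has mass $\theta$. Under the conditional law $\nu^*$ on that set, $(q,q')$ has law $\mu$, the mask is independent of $(q,q')$, and each coordinate keeps its marginal $\nu_i$.

Say that $(\alpha,\beta)$ *wins at* $u$ if $(\alpha-k_1,\beta-k_2)$ wins on $(q,q')$. The mask makes the reported answers uniform, so their rates are known without knowing a strategy.

| Probe | Scope | Rate |
|---|---|---|
| label probe $(i,j)$, for each label $j$ of qudit $i$ | $\{i\}$ | $\nu_i(j)$ |
| Alice probe $\alpha\in\mathbb Z_m$ | $\{1,2,6\}$ | $1/(2m)$ |
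| Bob probe $\beta\in\mathbb Z_m$ | $\{1,3,6\}$ | $1/(2m)$ |
| referee probe $(\alpha,\beta)\in\mathbb Z_m^2$ | $\{1,2,3,4,5\}$ | $\theta/m^2$ |

There are three kinds of pattern.

1. For untested $u$ and either $c$: the six label probes of $(u,c)$.
2. For tested $u$ and $(\alpha,\beta)$ winning at $u$: the label probes of $(u,0)$, the referee probe $(\alpha,\beta)$, and the Alice probe $\alpha$.
3. For tested $u$ and $(\alpha,\beta)$ winning at $u$: the label probes of $(u,1)$, the referee probe $(\alpha,\beta)$, and the Bob probe $\beta$.

Apply Proposition 4 with $\eta=10^{-8}$ and $K=10^8$. This fixes the absolute constant $\varepsilon$ used in the remaining sections, and assigns a design $\mathcal D_G$ to each game $G$.

**Theorem 1.** *(a) If $G$ has a perfect compatible strategy, then $\mathcal D_G$ is unsafe at scale 1.*

*(b) If $\mathcal D_G$ has a frustrated realization at scale $1+\varepsilon$, then the entangled value of $G$ is at least $0.96$. If that realization is diagonal, then the classical value is at least $0.96$.*

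## 7 The Sharp Threshold Cannot Be Computed

**Theorem 2.** *There is an absolute constant $\varepsilon>0$ and a computable map from Turing machines to designs such that:*

- *if the machine halts, the design is unsafe at scale $1$;*
- *if it does not halt, the design is safe at scale $1+\varepsilon$.*

*Every term acts on at most eight qudits, and all but six qudits lie in at most three scopes. In particular, membership in the commuting region is co-RE-complete, and no algorithm computes $\lambda^*(\mathcal D)$ to within $\varepsilon/3$.*

*Proof.* Compose Fact 1 with Theorem 1. Proposition 4(c) gives the bounds on scopes. Proposition 2(a) places membership in co-RE. The two cases have $\lambda^*\le1$ and $\lambda^*\ge1+\varepsilon$, so the stated approximation would decide halting. ∎

This limits both sides of the program.

**Corollary 1.** *(a) There is no computable function $d(\mathcal D)$ such that every design that is unsafe at scale 1 has a frustrated realization at scale $1+\varepsilon$ with all dimensions at most $d(\mathcal D)$.*

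*(b) Every recursively enumerable sufficient condition for safety at scale 1 fails to certify some design that is safe at scale $1+\varepsilon$.*

*Proof.* A function as in (a) would let us distinguish the cases of Theorem 2 by solving finitely many programs (1). A condition that certified every design in (b) would let us enumerate the non-halting machines. ∎

The classical and the unrestricted quantum lemmas both admit computable dimension bounds. Only the intermediate case does not.

## 8 An Explicit Example

The Mermin–Peres square is a $3\times3$ array of $\pm1$-valued observables on $\mathbb C^4$ (Mermin, 1990; Peres, 1990). They commute along each row and column. Their product is $+1$ on five of these six lines and $-1$ on the sixth.

In the associated game $G_0$ (Cleve et al., 2004), Alice receives a uniform line and Bob a uniform cell on that line. Alice assigns signs to her line with the required product, and Bob assigns a sign to his cell. They win if they agree. We encode answers in $\mathbb Z_4$, with Bob's two unused answers losing.

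**Corollary 2.** *The design $\mathcal D_{G_0}$ has $\lambda^*\le1$ and $\lambda^{\rm cl}\ge1+\varepsilon$.*

*Proof.* Measuring the observables is a perfect compatible strategy, so $\lambda^*\le1$. A deterministic classical strategy for Bob violates some line, and Alice must disagree with him on a cell of that line. The classical value is therefore at most $17/18<0.96$. If $\lambda^{\rm cl}<1+\varepsilon$, Proposition 2(b) would give a frustrated diagonal realization at scale $1+\varepsilon$, contradicting Theorem 1(b). ∎

Hence a classical improvement on Shearer's criterion can be false for commuting projectors.

## 9 Potential Critiques of the Result

**"The gap is very small."**
It is, and we have not tried to optimize it. Because it is independent of the design, however, the difficulty is not confined to ranks arbitrarily near the boundary of the region.

**"Frustration of a given Hamiltonian is decidable."**
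A local lemma makes a claim about every Hamiltonian with the given scopes and ranks, in every dimension. Theorem 2 concerns that claim. With dimensions fixed, Proposition 2(a) applies.

**"Physical systems have bounded degree."**
Six of our qudits have unbounded degree. The problem of He et al. (2019) concerns arbitrary interaction graphs, and that is the problem we settle. We make no claim about lattices.

**"Better commuting lemmas may still exist."**
They may. Corollary 1 rules out only an effective lemma that is optimal, or within a factor $1+\varepsilon$ of optimal, on all designs.

## 10 Future Work on Commuting Local Lemmas

Stratification and polynomial programming compute the classical threshold. For commuting projectors they give convergent primal bounds, and we have shown that no algorithm supplies matching dual bounds.

Three questions remain. Is the threshold computable when every qudit has bounded degree? Is there a single interaction graph for which membership is undecidable as the budgets vary? Finally, does Theorem 2 hold with every constant in place of $1+\varepsilon$?

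## A Constructing the Design

The algorithm of Proposition 4 has two stages. It uses $\sigma=1/(200K)$ and a chain length $n$, chosen in Appendix B, that depends only on $\eta$ and $K$.

### A.1 Making the Patterns Disjoint

Suppose probe $e$ lies in the patterns $F_1,\dots,F_\ell$, where $\ell\ge1$. For each $i\le\ell$, add a *copy qudit* and three probes whose scope is that qudit. These are $\mathrm{off}_{e,i}$, with rate $3/4$, and $\mathrm{next}_{e,i}$ and $\mathrm{out}_{e,i}$, each with rate $1/4$.

Replace $e$ in $F_i$ by $\mathrm{out}_{e,i}$. Add the patterns $\{e,\mathrm{off}_{e,1}\}$ and $\{\mathrm{next}_{e,i},\mathrm{off}_{e,i+1}\}$ for $i<\ell$. After doing this for every original probe, the patterns are pairwise disjoint. We call the result the *expanded scheme*.

### A.2 Attaching the Chains

Each probe $e$ of the expanded scheme receives its own *link* qudits $w_0,\dots,w_n$ and its own qudits $x_j,y_j,z_j$ for $1\le j\le n$. It also receives the terms below. The last column gives the projectors used to prove Proposition 4(a).

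| Term | Scope | Budget | Intended projector |
|---|---|---|---|
| base | $\{w_0\}$ | $1/2-\sigma$ | $[w_0\text{ is a base vector}]$ |
| signal | $S_e\cup\{w_0\}$ | $\sigma r_e$ | $O_e\otimes[w_0\text{ is the signal vector}]$ |
| $A_j$ | $\{w_{j-1},y_j,z_j\}$ | $1/8$ | $[w_{j-1}=0,\ y_j<z_j]$ |
| $B_j$ | $\{z_j,x_j\}$ | $1/4$ | $[z_j<x_j]$ |
| $C_j$ | $\{x_j,y_j\}$ | $1/4$ | $[x_j<y_j]$ |
| $D_j$ | $\{x_j,y_j,z_j,w_j\}$ | $1/8$ | $[x_j=y_j=z_j,\ w_j=1]$ |

Each pattern $F$ receives a *terminal* term with budget $2^{-|F|}$. Its scope consists of the last links $w_n$ of the probes in $F$. Its intended projector is the event that all these links equal 0.

In the intended realization, $w_0$ has $200K$ basis vectors. One is the signal vector, $100K-1$ are base vectors, and the other $100K$ make up the event $w_0=0$. All other chain qudits are qubits.

## B Proofs

### Proof of Proposition 1

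Expand $P_i$ in matrix units of $E_i$, and let $\mathcal A_i$ be the unital $*$-algebra on $W$ generated by the coefficients. Expanding $P_iP_j=P_jP_i$ in matrix units of $E_i\otimes E_j$ shows that distinct algebras commute.

Let the $W_s$ be the ranges of the nonzero products $\prod_i z_i$, where $z_i$ is a minimal central projector of $\mathcal A_i$. On each $W_s$ the algebras act as commuting full matrix algebras. This gives the tensor decomposition.

The normalized partial trace of $P_i$ over $E_i$ belongs to $\mathcal A_i$. Its normalized trace in the simple summand $z_i\mathcal A_i$ equals $\operatorname{tr}(P_i\mid s)$. This number therefore depends on $s$ only through $z_i$, so $\sum_s\operatorname{tr}(P_i\mid s)1_{W_s}\in\mathcal A_i$. The last two claims hold for the generators of $\mathcal A_i$, and hence for all its elements. ∎

### Proof of Proposition 2

Part (a) follows from the decidability of the theory of the reals (Tarski, 1951).

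For (b), take a frustrated classical system and a variable that lies in $\Delta$ scopes. For almost every value of this variable, the conditional probability of avoiding all events is zero. Map each such value to the vector of conditional probabilities of the $\Delta$ events. By Carathéodory's theorem, the mean of this vector is a convex combination of at most $\Delta+1$ of its values. Use that combination as the new law of the variable. This preserves frustration and every event probability.

Repeat for each variable and discard values of weight zero. Every assignment now triggers an event. There are finitely many possible truth tables, and each gives a polynomial program in the weights, so $\lambda^{\rm cl}$ is computable. Finally, perturb the weights to positive rationals and split each value into equally likely basis vectors. This gives a frustrated diagonal realization, with an arbitrarily small increase in scale. ∎

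### Proof of Proposition 3

Put $\phi(v)=\min(1,4v)$ and $\psi(v)=\min(4v,2\sqrt v)$. Let $A_y$ and $A_z$ be the normalized partial traces of $A$ onto $y$ and $z$. Use similar notation for $B$ and $C$.

*One term.* Let $J_y$ and $J_z$ be the spectral projectors of $A_y$ and $A_z$ for $[1/4,1]$, and set $\rho=\operatorname{tr}J_y\cdot\operatorname{tr}J_z$. Then
$$\operatorname{tr}\phi(A_y)=\operatorname{tr}J_y+4\operatorname{tr}[A(1-J_y)],$$
and likewise for $z$. We also have $(1-J_y)+(1-J_z)\ge1-J_yJ_z$ and $\operatorname{tr}(AJ_yJ_z)\le\rho$. Hence
$$\operatorname{tr}\phi(A_y)+\operatorname{tr}\phi(A_z)\ \ge\ 2\sqrt\rho+4\max(\operatorname{tr}A-\rho,0)\ \ge\ \psi(\operatorname{tr}A). \tag{2}$$
The last step is immediate if $\rho\ge\operatorname{tr}A$. On $[0,\operatorname{tr}A]$ the middle expression is concave in $\rho$, so it is smallest at an endpoint.

*One qudit.* We have $\operatorname{tr}[(1-\phi(A_z))(1-\phi(B_z))]\ge0$ and $0\le\phi(v)\le4v$. Therefore
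$$\operatorname{tr}\phi(A_z)+\operatorname{tr}\phi(B_z)\ \le\ 1+16\operatorname{tr}(A_zB_z)\ =\ 1+16\operatorname{tr}(AB). \tag{3}$$

*Combining.* Let $R=(1-A)(1-B)(1-C)$. Checking joint eigenvalues shows that
$$AB+BC+CA\le\tfrac32(A+B+C-1+R).$$
Sum (2) over the three terms and (3) over the three qudits. With $g(v)=v-\psi(v)/24$, the result rearranges to
$$\operatorname{tr}R\ \ge\ \tfrac78-g(\operatorname{tr}A)-g(\operatorname{tr}B)-g(\operatorname{tr}C).$$
The function $g$ is increasing and 1-Lipschitz, and $g(1/4)=5/24$. So
$$\operatorname{tr}R\ \ge\ \tfrac12-a+\frac{\psi(a)-1}{24}-\frac\varepsilon2 .$$
This is the claim for $a\ge1/4$. For $a\le1/4$, use $R\ge1-A-B-C$. ∎

### Proof of Proposition 4

Part (c) can be read from Appendix A. We choose the constants, prove (a) and (b) for the expanded scheme, and then return to the original scheme.

**Step 1: constants.** For small $\varepsilon\ge0$, write $\lambda=1+\varepsilon$ and
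$$f_\varepsilon(\kappa)=\frac{\lambda/8}{\tau\!\left(\frac{\lambda}{8(1-\kappa)}\right)-\varepsilon/2}.$$
Define two sequences by $\kappa^\pm_j=f_\varepsilon(\kappa^\pm_{j-1})$, starting from
$$\kappa_0^-=\lambda(\tfrac12-\sigma)+\sigma(1-\eta),\qquad \kappa_0^+=\lambda(\tfrac12-\sigma)+\sigma K .$$

First let $\varepsilon=0$. For $0\le d<1/2$, substitution gives $f_0(\frac12-d)=\frac12-\frac d{1+4d}$. Hence
$$\kappa_n^-=\frac12-\frac{\sigma\eta}{1+4n\sigma\eta}.$$
For $0\le d\le1/200$, put $\delta=2d/(1-2d)$. Then $\sqrt{1+\delta}-1\ge0.48\,\delta$, so
$$1-0.92\,\delta\ \le\ 4\tau\big((1+\delta)/4\big)\ \le\ 1 .$$
It follows that
$$\frac12\ \le\ f_0\big(\tfrac12+d\big)\ \le\ \frac12+\frac{0.92\,d}{1-3.84\,d}\ \le\ \frac12+0.94\,d .$$
Since $\sigma K=1/200$, we get $\frac12\le\kappa_n^+\le\frac12+0.94^n/200$.

Thus $\kappa_n^-$ falls below $1/2$ by an amount of order $1/n$, while $\kappa_n^+$ exceeds $1/2$ by an exponentially small amount. We may therefore fix $n$ so that, at $\varepsilon=0$,
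$$(1-\kappa_n^-)(1-\kappa_n^+)^{\ell-1}>\lambda\,2^{-\ell}\qquad(\ell=1,\dots,8). \tag{4}$$
By continuity, fix a rational $\varepsilon\in(0,\min(\eta,1/35)]$ for which (4) still holds, all $\kappa_j^\pm$ with $j\le n$ are below 1, and the denominators defining them are positive.

**Step 2: part (a) for the expanded scheme.** The intended projectors commute and meet their budgets. If they have a common kernel, it contains the product of a joint eigenvector of the $O_e$ with a basis state of the chains. On that vector, all probes of some pattern $F$ equal 1.

For $e\in F$, the base and signal terms force $w_0=0$. If $w_{j-1}=0$, then $A_j,B_j,C_j$ force $x_j\ge y_j\ge z_j\ge x_j$, and $D_j$ then forces $w_j=0$. All last links of $F$ therefore equal 0, which violates the terminal term. So the realization is frustrated.

**Step 3: part (b) for the expanded scheme.** Take a realization at scale $\lambda$. Apply Proposition 1 to each link qudit. Also apply it to the tensor product of all core and copy qudits, regarded as a single site. Its hypothesis holds because terms that meet at one of these sites meet nowhere else.

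For strata $\omega$ of the combined site, define
$$L_e=\sigma^{-1}\sum_\omega\operatorname{tr}(\mathrm{signal}_e\mid\omega)\,1_\omega .$$
These operators are positive semidefinite, commute, and satisfy $\operatorname{tr}L_e\le\lambda r_e$. By Proposition 1 they have scopes $S_e$, and they are diagonal if the realization is.

Suppose that on some stratum $\omega$ no load exceeds $K$ and every pattern contains an unlit probe. We show that the realization is not frustrated.

After choosing a stratum at every stratified site, the terms split into groups that act on disjoint tensor factors. Each base, signal or terminal term forms its own group, and each quadruple $(A_j,B_j,C_j,D_j)$ forms a group. It suffices to choose strata so that every group has a nonzero common kernel. For a single term, this means that its conditional trace is below 1.

Fix $\omega$ and one chain. Call a stratum of $w_0$ *free* if the base and signal terms both have conditional trace below 1 there. For $j\ge1$, call a stratum of $w_j$ free if, together with some free stratum of $w_{j-1}$, it gives the $j$th quadruple a nonzero common kernel. Call all other strata *blocked*.

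By Markov's inequality, the blocked mass at $w_0$ is at most $\lambda(\frac12-\sigma)+\sigma L_e(\omega)$. This is at most $\kappa_0^+$, and at most $\kappa_0^-$ if $e$ is unlit.

Now suppose the blocked mass at $w_{j-1}$ is at most $\kappa=\kappa_{j-1}^\pm$. Some free stratum $s$ has
$$\operatorname{tr}(A_j\mid s)\le a:=\frac{\lambda}{8(1-\kappa)} .$$
Restrict to $s$ and absorb its space into $y_j$. By Proposition 3, the projector $R=(1-A_j)(1-B_j)(1-C_j)$ then has trace at least $\tau(a)-\varepsilon/2$.

If a stratum $s'$ of $w_j$ is blocked, then $R(1-D_j)=0$ after restriction to $s$ and $s'$. Hence $\operatorname{tr}(D_j\mid s')\ge\tau(a)-\varepsilon/2$. Since $\operatorname{tr}D_j\le\lambda/8$, Markov's inequality bounds the blocked mass at $w_j$ by $f_\varepsilon(\kappa)=\kappa_j^\pm$.

By induction and (4), the tuples of free strata at the last links of any pattern $F$ have mass greater than $\lambda2^{-|F|}$. The terminal term therefore has conditional trace below 1 on one such tuple. Choose that tuple. These choices do not conflict, because the patterns are disjoint. For a probe in no pattern, choose any free stratum of its last link. Then move backward along each chain, using the definition of a free stratum. Every group now has a nonzero common kernel, as required.

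**Step 4: the original scheme.** For (a), make each copy qudit four-dimensional. Let $\mathrm{next}$ and $\mathrm{out}$ project onto its first basis vector, and let $\mathrm{off}$ be the complementary projector.

On any joint eigenvector, all probes of some original pattern $F$ equal 1. Suppose that none of the added two-element patterns has both probes equal to 1. Then for $e\in F$ we get, in turn, $\mathrm{off}_{e,1}=0$, $\mathrm{next}_{e,1}=1$, $\mathrm{off}_{e,2}=0$, and so on. Every $\mathrm{out}_{e,i}$ thus equals 1, and so do all probes of the pattern that replaced $F$. Step 2 now applies.

For (b), take the loads given by Step 3. On a copy qudit, the two operators
$$L_{\rm off}+\tfrac14(L_{\rm next}+L_{\rm out})\qquad\text{and}\qquad L_{\rm next}+L_{\rm out}+\tfrac14L_{\rm off}$$
each have trace at most $7\lambda/8\le9/10$. So there is a joint eigenvector on which $\mathrm{off}$ is unlit, and one on which $\mathrm{next}$ and $\mathrm{out}$ are unlit. On both, all three loads are below $4\le K$.

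Suppose that on some joint eigenvector of the original probes, no load exceeds $K$ and every original pattern contains an unlit probe. Tensor it with eigenvectors of the first kind on the copies of lit probes, and of the second kind on the copies of unlit probes. Then no load exceeds $K$, and every pattern of the expanded scheme contains an unlit probe. By Step 3, the realization is not frustrated. This proves (b). ∎

### Proof of Theorem 1

**Part (a).** Let the perfect compatible strategy act on $\mathcal H$. Give qudit $i$ a basis in which a fraction $\nu_i(j)$ of the vectors carry label $j$, and tensor qudit 1 with $\mathcal H$. Label probes project onto their labels. On the subspace with labels $(u,c)$, define the other probes as follows.

- The Alice probe $\alpha$ is $M^q_{\alpha-k_1}$ if $c=0$, and zero otherwise.
- The Bob probe $\beta$ is $N^{q'}_{\beta-k_2}$ if $c=1$, and zero otherwise.
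- The referee probe $(\alpha,\beta)$ is $M^q_{\alpha-k_1}N^{q'}_{\beta-k_2}$ if $u$ is tested, and zero otherwise.

If $u$ is untested, only one measurement appears. If $u$ is tested, then $\mu(q,q')>0$ and the two measurements commute. The probes are therefore commuting projectors. They have the required scopes, and averaging over $k$ shows that their traces equal their rates.

A joint eigenvector with untested labels has a pattern of the first kind. With tested labels, exactly one referee probe equals 1. It wins at $u$ and agrees with the active player, giving a pattern of the second or third kind. Proposition 4(a) applies.

**Part (b).** Take the loads from Proposition 4(b). They commute, so the normalized trace gives a joint distribution to their eigenvalues. Let $\Gamma$ be the event that no load exceeds $K=1/\eta$. On $\Gamma$, all probes of some pattern are lit.

We use two counting facts. The number of lit probes in a family is at most its total load divided by $1-\eta$. Also, if a nonnegative integer-valued $X$ satisfies $X\ge1$ on $\Gamma$, then under any finite measure
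$$\Pr(\Gamma,\ X\ge2)\le\mathbb E X-\Pr(\Gamma). \tag{5}$$

*Step 1: most labels have nearly their intended mass.* The rates sum to at most 8, so Markov's inequality gives $\Pr(\Gamma)\ge1-9\eta$. The number of lit label probes of qudit $i$ is at least 1 on $\Gamma$, and its mean is at most $1+3\eta$.

Let $\Pi_{i,j}$ project onto the event that $(i,j)$ is the only lit label probe of qudit $i$ and has load at most $K$. These projectors have scope $\{i\}$, commute with all loads, and are orthogonal for different $j$. By (5) and Markov's inequality,
$$\sum_j\operatorname{tr}\Pi_{i,j}\ge1-21\eta,\qquad \operatorname{tr}\Pi_{i,j}\le(1+3\eta)\nu_i(j).$$

Call $j$ *good* if $\operatorname{tr}\Pi_{i,j}\ge0.999\,\nu_i(j)$. The differences $(1+3\eta)\nu_i(j)-\operatorname{tr}\Pi_{i,j}$ are nonnegative and sum to at most $24\eta$. The labels that are not good therefore have $\nu_i$-mass at most $24\eta/0.001=0.00024$. In particular, both coin labels are good.

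Call $u$ good if its five labels are good. Since $\nu^*$ has marginals $\nu_i$, the good tuples have $\nu^*$-mass at least $0.9988$.

*Step 2: the referee agrees with the active player.* Let $E_{i,j}$ be the range of $\Pi_{i,j}$ in qudit $i$, and put $E_u=\bigotimes_{i\le5}E_{i,u_i}$. For each $c$, define a measure $\Pr_c$ as follows. Give each good tested $u$ the weight $\nu^*(u)$, and distribute the loads according to the normalized trace on $E_u\otimes E_{6,c}$.

Let $L_A,L_B,L_R$ be the total loads of the Alice, Bob and referee probes. Under $\nu^*$, the pair $(k,q)$ has law $\nu_1\otimes\nu_2$. Since $L_A$ has scope $\{1,2,6\}$,
$$\mathbb E_cL_A\ \le\ \sum_{k,q\text{ good}}\nu_1(k)\nu_2(q)\,
\frac{\operatorname{tr}(L_A\Pi_{1,k}\Pi_{2,q}\Pi_{6,c})}{\operatorname{tr}\Pi_{1,k}\,\operatorname{tr}\Pi_{2,q}\,\operatorname{tr}\Pi_{6,c}}
\ \le\ \frac{2\operatorname{tr}L_A}{0.999^3}\ \le\ \frac{1+\eta}{0.999^3}.$$
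The same bound holds for $L_B$. Since $\nu^*(u)=\nu(u)/\theta$ on tested tuples, the same calculation gives
$$\mathbb E_cL_R\ \le\ \frac{\operatorname{tr}L_R}{\theta\cdot0.999^5}\ \le\ \frac{1+\eta}{0.999^5}.$$
For each of these three families, the total load and the number of lit probes thus have integral at most $1.006$. No label load exceeds $K$ on $E_u\otimes E_{6,c}$. Hence
$$\Pr\nolimits_c(\Gamma)\ge0.9988-3(1.006)\eta\ge0.998 .$$

On $\Gamma$, the lit pattern must have labels $(u,c)$. It therefore contains a referee probe that wins at $u$ and the matching probe of the active player. Apply (5) to these two families. With mass at least $0.998-2(0.008)>0.98$, exactly one referee probe and exactly one probe of the active player are lit, they agree, and the referee's answers win.

*Step 3: a strategy for the game.* Let $M_\alpha$ project onto the event that $\alpha$ is the only lit Alice probe. Add the remaining space to $M_0$, so that these projectors form a measurement. Define $N_\beta$ likewise for Bob. Let $R_{\alpha\beta}$ project onto the event that $(\alpha,\beta)$ is the only lit referee probe.

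All these operators commute with the $\Pi_{i,j}$. For good labels, they restrict to

- $M_\alpha^{k,q}$ on $E_{1,k}\otimes E_{2,q}\otimes E_{6,0}$;
- $N_\beta^{k,q'}$ on $E_{1,k}\otimes E_{3,q'}\otimes E_{6,1}$;
- $R^u_{\alpha\beta}$ on $E_u$.

Regard them as operators $M,N,R$ on $E_u\otimes E_{6,0}\otimes E_{6,1}$, where the two coin subspaces are now separate tensor factors. The projector $R$ commutes with both $M$ and $N$, although $M$ and $N$ need not commute with each other. Thus $\operatorname{tr}[(1-R)MN]\ge0$ and $\operatorname{tr}[R(1-M)(1-N)]\ge0$, since each is the trace of a product of two positive semidefinite operators. Together these give
$$\operatorname{tr}(MN)\ \ge\ \operatorname{tr}(RM)+\operatorname{tr}(RN)-\operatorname{tr}R .$$

Sum over the $(\alpha,\beta)$ that win at $u$, and then over good tested $u$ with weights $\nu^*(u)$. By Step 2, and because $\sum_{\alpha,\beta}R^u_{\alpha\beta}\le1$,
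$$\sum_{u\text{ good}}\nu^*(u)\sum_{(\alpha,\beta)\text{ wins at }u}\operatorname{tr}\big(M_\alpha^{k,q}N_\beta^{k,q'}\big)\ \ge\ 0.98+0.98-1=0.96 .$$
Under $\nu^*$, the mask is independent of $(q,q')\sim\mu$. Some good $k$ therefore satisfies
$$\sum_{q,q'\text{ good}}\mu(q,q')\sum_{(a,b)\text{ wins on }(q,q')}\operatorname{tr}\big(M_{a+k_1}^{k,q}N_{b+k_2}^{k,q'}\big)\ \ge\ 0.96 .$$

Extend these measurements by identities to the single space
$$E_{1,k}\otimes E_{6,0}\otimes E_{6,1}\otimes\bigotimes_{q\text{ good}}E_{2,q}\otimes\bigotimes_{q'\text{ good}}E_{3,q'},$$
which leaves normalized traces unchanged. Answer 0 to every other question. By Section 3.2, this is an entangled strategy that wins with probability at least $0.96$.

If the realization is diagonal, then so are the loads. Every $E_{i,j}$ is then spanned by basis vectors and every measurement above is diagonal, so the strategy is classical. ∎
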